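# Wulff symmetry of ground states and the semilinear Serrin problem for the anisotropic p-Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every positive decaying solution of the anisotropic scalar field equation $-\Delta_p^Hu+u^{p-1}=u^q$ in $\mathbb R^n$ is Wulff symmetric and unique up to translation. This holds for all $n\ge2$, all $p>1$ and all subcritical $q>p-1$. We also solve the anisotropic Serrin problem for every power nonlinearity, including the first eigenfunction, with no regularity assumption on the domain. Both results hold for wider classes of nonlinearities. The proof combines a maximum principle for a $P$-function, an inequality of soap bubble type, and the Pohozaev identity.

## 1. Introduction

Let $n\ge2$, $1<p<\infty$ and $p'=p/(p-1)$. Put $p^*=np/(n-p)$ if $p<n$, and $p^*=\infty$ otherwise.

Let $H:\mathbb R^n\to[0,\infty)$ be positively $1$-homogeneous. Away from the origin, assume that $H$ is positive and locally $C^{2,\gamma}$ for some $\gamma>0$, and that $D^2(H^2)$ is positive definite. We do not assume that $H$ is even. Set
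$$W=\frac{H^p}{p},\qquad \Delta_p^Hu=\operatorname{div}\big(\nabla W(\nabla u)\big),\qquad H^\circ(x)=\sup_{\xi\ne0}\frac{x\cdot\xi}{H(\xi)}.$$
The *Wulff balls* are the sets $B_R(z)=\{x:H^\circ(z-x)<R\}$, with $B_\infty(z)=\mathbb R^n$. We study
$$-\Delta_p^Hu=f(u).\tag{1.1}$$
A *solution* means a $C^1$ weak solution. Locally bounded weak solutions are of this class [Di, To].

### Known results

For the Euclidean Laplacian, positive decaying solutions of $-\Delta u+u=u^q$ are radial by Gidas–Ni–Nirenberg [GNN], and unique up to translation by Kwong [Kw]. Serrin [Se] proved that a smooth bounded domain is a ball if it carries a positive solution of $-\Delta u=f(u)$ with zero Dirichlet and constant Neumann data. For the Euclidean $p$-Laplacian, see [SZ, CWZ] for symmetry and [PS, ST] for uniqueness among radial functions.

These symmetry proofs use moving planes or Steiner symmetrization, neither of which is available for a general $H$. To my knowledge, the best anisotropic results are the following.

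* **Entire solutions.** Convex symmetrization [AFTL] treats minimizers only. General solutions have been classified for the critical, scale-invariant equations. For $f(u)=u^{p^*-1}$ this is due to Ciraolo–Figalli–Roncoroni [CFR] under finite energy (see also [ACG]), and to Le [Le] without that assumption. For $f(u)=e^u$ with $p=n$ and finite mass, it is due to Ciraolo–Li [CL].
* **The Dirichlet problem in a Wulff ball.** Dipierro–Poggesi–Valdinoci [DPV] prove symmetry for $f\ge0$. When $p<n$ they also require $\phi\le f\le p^*\phi$ for some nonincreasing $\phi$.
* **Serrin's problem.** It is solved for constant $f$, by Cianchi–Salani [CS] and Wang–Xia [WX] for $p=2$, and by Bianchini–Ciraolo [BC] for all $p$. The recent work on rough domains [FZ] and on stability [CGPS] also concerns constant $f$.

These results leave open the subcritical scalar field equation, and Serrin's problem for the first eigenfunction, even for $p=2$. The usual substitute for moving planes is Weinberger's argument [We]. As the survey [Ma] observes, it was known to work only for the torsion problem and some restricted extensions of it.

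### New results

Let $0<T\le\infty$, $f\in C([0,T))\cap C^1((0,T))$, and $F_0(t)=\int_0^tf$.

**Theorem A (ground states).** *Assume that $f(0)=0$ and that, for some $b\in(0,T)$,*

* *(A1) $f<0$ on $(0,b)$ and $f>0$ on $(b,T)$;*
* *(A2) $(F_0/f)'>\frac1p-\frac1n$ on $(0,b)$;*
* *(A3) $tf'(t)/f(t)$ is nonincreasing on $(b,T)$.*

*Let $u:\mathbb R^n\to[0,T)$ be a nonzero solution of (1.1) that tends to $0$ at infinity. Then every component of $\{u>0\}$ is a Wulff ball $B_R(z)$, with $0<R\le\infty$, on which*
$$u(x)=U\big(H^\circ(z-x)\big).\tag{1.2}$$
*The profile $U$ is strictly decreasing. Both $R$ and $U$ depend only on $n,p,f$, and not on $u$ or $H$.*

**Theorem B (Serrin's problem).** *Assume that $f>0$ and $(F_0/f)'\ge\frac1p-\frac1n$ on $(0,T)$. Let $\Omega\subset\mathbb R^n$ be a nonempty bounded open set and let $c>0$. Suppose that $u:\Omega\to(0,T)$ solves (1.1) and*
$$u(x)\to0,\qquad H(\nabla u(x))\to c\qquad\text{as }\operatorname{dist}(x,\partial\Omega)\to0.\tag{1.3}$$
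*Then every component of $\Omega$ is a Wulff ball $B_R(z)$ on which (1.2) holds. The profile $U$ is strictly decreasing, and $R$ and $U$ depend only on $n,p,f,c$.*

The model equations are covered in their full range.

**Corollary C.** *Theorem A applies to $f(t)=t^q-t^s$ whenever $0<s<q<p^*-1$, and to $f(t)=t^{p-1}\log t$. In particular:*

1. *For $1<q<2^*-1$, the positive decaying solutions of $-\Delta_2^Hu+u=u^q$ in $\mathbb R^n$ are exactly the functions $Q(H^\circ(z-x))$, where $Q$ is the profile of the Euclidean ground state.*
2. *The positive decaying solutions of $-\Delta_p^Hu=u^{p-1}\log u$ in $\mathbb R^n$ are exactly the functions*
$$\exp\Big(\frac np-(p-1)\big(H^\circ(z-x)/p\big)^{p'}\Big).$$

**Corollary D.** *Let $\lambda>0$ and $q\ge0$. If a bounded domain carries a positive solution of $-\Delta_p^Hu=\lambda u^q$ satisfying (1.3) with $c>0$, then it is a Wulff ball. The same holds for (1.1) when $f$ is positive and nonincreasing, when $p\ge2$ and $f$ is positive and concave, and when $p\ge n$ and $f(t)=\lambda e^t$.*

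The case $q=p-1$ is the overdetermined problem satisfied by critical domains of the first anisotropic eigenvalue under a volume constraint.

We do not treat arbitrary $f$. Some restriction is necessary for the uniqueness in Theorem A, even for the Laplacian [DDG].

### The method

We start from the idea of Poggesi [Po] for exterior $p$-harmonic functions. There, the maximum principle for a $P$-function and the Pohozaev identity yield a one-sided comparison between the mean curvature of $\partial\Omega$ and $|\partial\Omega|/(n|\Omega|)$. A soap bubble theorem then forces equality.

For a general $f$ there is no explicit $P$-function that is constant on the radial solution, and in Theorem A there may be no boundary. We therefore carry out this scheme on all levels at once.

1. The maximum of $P$ over $\{u\le t\}$ defines a one-dimensional model.
2. The maximum principle gives the inequality "mean curvature $\le$ area$/(n\cdot$volume$)$" at every level of the model.
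3. A test function built from the model turns the Pohozaev identity for $u$ into equality at every level.

Several ingredients come from elsewhere. The function $P$ is Modica's [Mo], in the anisotropic form of [CFV]. Comparison with one-dimensional models is in the spirit of Kröger [Kr] and Bakry–Qian [BQ]. The quotient $F_0/f$ and hypotheses like (A2) and (A3) come from the radial uniqueness theory of Erbe–Tang [ET], Pucci–Serrin [PS] and Serrin–Tang [ST]. We do not use their uniqueness theorems.

## 2. Preliminaries

We use the standard facts that $W$ is $C^1$ and strictly convex, that $D^2W>0$ away from $0$, and that for $\xi,y\neq0$
$$\nabla W(\xi)\cdot\xi=H(\xi)^p,\qquad D^2W(\xi)\xi=(p-1)\nabla W(\xi),$$
$$H^\circ(\nabla W(\xi))=H(\xi)^{p-1},\qquad \nabla W(\nabla H^\circ(y))=y/H^\circ(y).$$
By the last identity, if $r=H^\circ(z-x)$ and $U'\le0$, then
$$-\Delta_p^H\,U(r)=r^{1-n}\big(r^{n-1}|U'|^{p-1}\big)'.\tag{2.1}$$

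We prove Theorems A and B together, with the following conventions.

* In case A, put $\Omega=\{u>0\}$ and $F=F_0$.
* In case B, put $b=0$ and $F=F_0-c^p/p'$.

Sets such as $\{u\le t\}$ are understood as subsets of $\Omega$. Define
$$m=\max u,\qquad X=\nabla W(\nabla u),\qquad g=H(\nabla u)^p=X\cdot\nabla u,\qquad P=\frac g{p'}+F(u),$$
$$a=\frac{n-p}p,\qquad N(t)=nF(t)-a\,tf(t),\qquad \Phi=\frac Nf\quad\text{where }f\ne0.$$

For each $t>0$, the set $\{u\ge t\}$ is compact. Hence $u$ has infimum $0$ on every component of $\Omega$, and takes every value in $(0,m]$. Moreover,
$$P\to0\quad\text{uniformly as }u\to0.\tag{2.2}$$
In case B this follows from (1.3). In case A, $\nabla u$ vanishes at the zeros of $u$. It also tends to $0$ at infinity, because $u\to0$ and $\nabla u$ is uniformly Hölder continuous by the interior estimates of [Di, To].

Let $\phi$ be continuous and piecewise $C^1$ on $[0,m]$, and zero near $0$. Testing (1.1) with $\phi(u)$ gives
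$$\int_\Omega\phi'(u)\,g=\int_\Omega f(u)\phi(u).\tag{2.3}$$

**Lemma 1.**

*(i) In case A, $\Phi$ is strictly increasing on $(0,b)$ and $\Phi(0^+)=0$. In particular, $F/f\to0$ at $0$.*

*(ii) In both cases, if $t\in(0,T)$ and $F(t)\ge0$, then $t>b$. Moreover, either $N<0$ on $(0,t]$ or $\Phi$ is strictly increasing on $[t,T)$.*

*Proof.* Note that $\Phi'=n\big[(F/f)'-(\frac1p-\frac1n)\big]$.

(i) Monotonicity follows from (A2). The positive function $F/f=(\Phi+at)/n$ therefore has a finite limit at $0$. If this limit were positive, $(\log|F|)'$ would be bounded near $0$, contradicting $F(0)=0$.

(ii) We have $t>b$ because $F<0$ on $(0,b]$.

In case B, $0\le F<F_0$ on $[t,T)$. On this interval, $(F/f)'=1-Ff'/f^2$ is at least $1$ where $f'\le0$, and exceeds $(F_0/f)'$ where $f'>0$. Thus $\Phi'>0$.

In case A, let $\beta\in(b,t]$ be the zero of $F$. Put $k(\tau)=\tau f'/f$ and $\sigma(\tau)=F/(\tau f)$. For $\tau\ge\beta$, (A3) gives
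$$\tau f(\tau)>\tau f(\tau)-\beta f(\beta)=\int_\beta^\tau(1+k)f\ge(1+k(\tau))F(\tau).$$
Hence $\tau\sigma'=1-(1+k)\sigma>0$ on $[\beta,T)$. Since $\Phi(\tau)=\tau(n\sigma(\tau)-a)$, the function $\Phi$ is strictly increasing on $[t,T)$ if $\Phi(t)\ge0$.

If $\Phi(t)<0$, then $a>n\sigma(t)\ge0$, and $N<0$ on $[\beta,t]$. On $[b,\beta)$ we have $N=nF-a\tau f<0$. On $(0,b)$ we have $N=\Phi f<0$ by (i). ∎

**Lemma 2 (Pohozaev identity).** *The functions $f(u)$, $F(u)$ and $g$ are integrable on $\Omega$, and*
$$\int_\Omega N(u)=0,\qquad n\int_\Omega P=(n-1)\int_\Omega g>0.\tag{2.4}$$

*Proof.* In case B, $f(u)$ and $F(u)$ are bounded on a bounded set. In case A, apply (2.3) to nondecreasing cutoffs $\phi\uparrow1$. The left side is nonnegative, so
$$\int_{\{u<b\}}|f(u)|\le\int_{\{u>b\}}f(u)<\infty.$$
Lemma 1(i) then gives $F(u)\in L^1$. In both cases, taking $\phi=(t-\varepsilon)_+$ and letting $\varepsilon\to0$ gives $\int g=\int uf(u)<\infty$. Since $n/p'+a=n-1$, it remains to prove
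$$n\int_\Omega F(u)=a\int_\Omega g.\tag{2.5}$$

Let $Y$ be a $C^1$ vector field with compact support in the domain of the equation. By convexity, $u$ minimizes $v\mapsto\int(W(\nabla v)-f(u)v)$ under compactly supported perturbations. Take $v=u\circ(\mathrm{id}+\varepsilon Y)^{-1}$, change variables in the gradient term, and differentiate at $\varepsilon=0$. This gives the usual identity (compare [DMS])
$$\int\Big[\Big(\frac gp-F(u)\Big)\operatorname{div}Y-\nabla u\cdot(DY)X\Big]=0.$$

In case A, take $Y=\theta(x/r)x$, where $\theta\in C_c^\infty$ equals $1$ near $0$. Letting $r\to\infty$ gives (2.5).

In case B, take $Y=\chi(u)x$, where $\chi$ is smooth and nondecreasing, $\chi=0$ on $[0,\varepsilon]$, and $\chi=1$ on $[2\varepsilon,\infty)$. Then
$$\int_\Omega\chi(u)\big(ag-nF(u)\big)=\int_\Omega\chi'(u)\,P\;x\cdot\nabla u.$$
Since $c>0$, we have $|x\cdot\nabla u|\le Cg$ on $\{u\le2\varepsilon\}$ for all small $\varepsilon$. By (2.3), the right side is bounded in absolute value by $C\sup_{\{u\le2\varepsilon\}}|P|\int_\Omega f(u)$. This tends to $0$ by (2.2). ∎

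**Two solutions at once.** To obtain uniqueness, we allow from now on the following more general situation. Take two solutions with the same $n,p,f$ (and the same $c$ in case B), possibly for different $H$. Place them in two disjoint copies of $\mathbb R^n$, and regard them as a single function $u$ on the disjoint union $\Omega$ of their domains. Let $m$ be the larger of their maxima. Superlevel sets remain compact, and (2.2)–(2.4) remain true. Nothing below requires $\Omega$ to be connected.

## 3. The maximum principle for the P-function

On the open set $\Omega^*=\{\nabla u\ne0\}$, the function $u$ is $C^2$. Indeed, its difference quotients locally solve uniformly elliptic equations in divergence form, with uniformly Hölder coefficients and bounded right sides. The $C^{1,\alpha}$ estimate [GT, Theorem 8.32] applies to them.

On $\Omega^*$ put
$$A=\frac{D^2W(\nabla u)}{p-1},\qquad S=DX=(p-1)A\,D^2u,\qquad Lv=\operatorname{div}(A\nabla v).$$
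Then $A\nabla u=X$ and $\operatorname{tr}S=-f(u)$. For $\psi\in C^2$ it follows that
$$L\psi(u)=\psi''(u)g-f(u)\psi'(u).\tag{3.1}$$

**Lemma 3.** *In the sense of distributions on $\Omega^*$, $LP$ equals the continuous function $\operatorname{tr}(S^2)-f(u)^2$. At a point where $\nabla P=\xi\nabla u$ for some $\xi\in\mathbb R$, we have $SX=(\xi-f)X$ and*
$$LP\ge\frac n{n-1}\xi^2-2f\xi.\tag{3.2}$$
*If equality holds, then $Sv=-\frac\xi{n-1}v$ for all $v\perp\nabla u$.*

*Proof.* We have $\nabla P=(p-1)D^2u\,X+f\nabla u$. Therefore
$$A\nabla P=SX+fX=(DX)X-(\operatorname{div}X)X.$$
For a smooth field $X$, the last expression has divergence $\operatorname{tr}((DX)^2)-(\operatorname{div}X)^2$. By mollification, this holds in distributions for $C^1$ fields.

If $\nabla P=\xi\nabla u$, the same formula gives $SX=(\xi-f)X$. The matrix $S$ is self-adjoint for the scalar product $A^{-1}v\cdot v'$. For this product, the orthogonal complement of $X$ is $\{v:v\cdot\nabla u=0\}$. So $S$ preserves this hyperplane and is diagonalizable on it, with $n-1$ real eigenvalues whose sum is $-\xi$. Cauchy–Schwarz gives
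$$\operatorname{tr}(S^2)\ge(\xi-f)^2+\frac{\xi^2}{n-1},$$
with equality only if those eigenvalues coincide. ∎

For $0<t<m$ define
$$E(t)=\sup_{\{u\le t\}}P,\qquad w(t)=p'\big(E(t)-F(t)\big).$$
By (2.2) and compactness of superlevel sets, $E$ is bounded, nonnegative, nondecreasing and upper semicontinuous, and $E(0^+)=0$. By definition,
$$g\le w(u)\quad\text{on }\{u<m\}.\tag{3.3}$$
Compactness also gives the following alternative for each $t$:
$$E(t)=\max_{\{u=t\}}P,\quad\text{or}\quad E\text{ is constant on some interval }(t-\varepsilon,t].\tag{3.4}$$

**Lemma 4.** *On $(0,m)$, the function $w$ is positive and $E$ is locally semiconvex. In the sense of measures,*
$$E''\ge\frac1w\Big(\frac n{n-1}(E')^2-fE'\Big).\tag{3.5}$$

*Proof. Step 1: $w$ is locally bounded away from zero.* Near a point where $F<0$, use $w\ge-p'F$.

Suppose instead that $F(t)\ge0$. Then $t>b$, so $-\Delta_p^Hu>0$ in $\{u>t\}$. Choose a Wulff ball $B_r(z)\subset\{u>t\}$ whose boundary contains a point $y$ with $u(y)=t$. By (2.1), the function
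$$v(x)=t+\varepsilon\int_{H^\circ(z-x)}^r\tau^{-\frac{n-1}{p-1}}\,d\tau$$
satisfies $\Delta_p^Hv=0$ away from $z$. For small $\varepsilon>0$, weak comparison gives $u\ge v$ in $B_r(z)\setminus B_{r/2}(z)$. Hence $\nabla u(y)\ne0$. Every level close to $t$ therefore contains a point where $g\ge g(y)/2$, and (3.3) gives the claim.

*Step 2: the inequality in the viscosity sense.* Let $\psi\in C^2$ touch $E$ from above at $t$. We claim that
$$w\psi''\ge\frac n{n-1}(\psi')^2-f\psi'\quad\text{at }t.\tag{3.6}$$
If $E$ is constant to the left of $t$, then $\psi$ has a local minimum at $t$, because $E$ is nondecreasing. In that case (3.6) is clear.

Otherwise, (3.4) gives a point $y$ with $u(y)=t$ and $P(y)=E(t)$. Then $g(y)=w(t)>0$, so $y\in\Omega^*$. The function $P-\psi(u)$ has a local maximum at $y$. In particular, $\nabla P=\psi'(t)\nabla u$ there. By (3.1) and (3.2),
$$L\big(P-\psi(u)\big)(y)\ge\frac n{n-1}(\psi')^2-f\psi'-w\psi''.$$
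If (3.6) failed, the continuous function $L(P-\psi(u))$ would be positive near $y$. The strong maximum principle for weak subsolutions [GT, Theorem 8.19] would make $P-\psi(u)$ constant near $y$, contradicting that positivity.

*Step 3: the inequality in the sense of measures.* The right side of (3.6) is at least $-f^2/4$. By Step 1, on each compact subinterval there is a $C$ such that $\psi''\ge-C$ at every point of contact. An upper semicontinuous function whose upper test functions all have nonnegative second derivative is convex. Thus $E+Ct^2/2$ is convex there.

It follows that $E''$ is a measure with nonnegative singular part, and that $E$ has a second-order Taylor expansion almost everywhere. Applying (3.6) at these points bounds the absolutely continuous part of $E''$ and proves (3.5). ∎

For $f=F=0$ and $p<n$, the functions $E=Ct^{p(n-1)/(n-p)}$ give equality in (3.5). This is the exponent in the $P$-function of [Po], so Lemma 4 is a semilinear form of the maximum principle used there.

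## 4. A soap bubble inequality for the model

By Lemma 4, $w$ is continuous and positive. Fix a positive solution $j\in C^1((0,m))$ of
$$j'=-\frac fw\,j,$$
and define
$$d\mu=\frac jw\,dt,\qquad V(t)=\mu\big((t,m)\big).$$
Note that $f\,d\mu=-j'\,dt$.

To interpret these quantities, consider a Euclidean radial solution. Up to a common factor, $j$ is the flux through $\{u=t\}$, $j/w^{1/p'}$ is the area of this sphere, and $V$ is the volume it encloses. Its mean curvature is $E'/((n-1)w^{1/p'})$. Thus (4.1) below reads "mean curvature $\le$ area$/(n\cdot$volume$)$".

**Lemma 5.** *The function $V$ is finite on $(0,m)$, and*
$$h:=(n-1)j-nE'V\ge0\quad\text{a.e. in }(0,m).\tag{4.1}$$
*Moreover, $m>b$ and $w(m^-)=j(m^-)=0$. The function $j$ is bounded, and $f,F\in L^1(\mu)$.*

*Proof.* Let $E'$ denote the right derivative, and put $y=E'/j\ge0$. By (3.5),
$$y'\ge\frac n{n-1}\,y^2\,\frac jw$$
as measures. In particular, $y$ is nondecreasing. If $y(t)>0$, then $-1/y$ is negative and nondecreasing on $[t,m)$, and its derivative is at least $\frac n{n-1}\frac jw$ almost everywhere. Hence
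$$\frac1{y(t)}\ge\frac n{n-1}V(t).\tag{4.2}$$

By (2.4), $P$ is positive somewhere. If this happens where $u<m$, then $E\not\equiv0$. If it happens where $u=m$, then $F(m)>0$, and again $E\not\equiv0$ because $E\ge F$. Since $E(0^+)=0$, we conclude that $y>0$ near $m$. Now (4.2) shows that $V$ is finite. It also gives (4.1) where $y>0$, and (4.1) is trivial where $y=0$.

Near $m$, the function $E$ is strictly increasing. So (3.4) gives $w(t)=\max_{\{u=t\}}g$, which tends to $0$ as $t\to m$. Hence $F(m)=E(m^-)>0$, and therefore $m>b$ and $f(m)>0$. Also,
$$w(t)\le p'\big(F(m)-F(t)\big)\le C(m-t).$$
The equation $(\log j)'=-f/w$ now gives $j(m^-)=0$.

It remains to consider $t$ near $0$. In case B, $w(0^+)=c^p>0$. Thus $j(0^+)\in(0,\infty)$ and $\mu$ is finite. In case A, $j$ increases on $(0,b)$ and $\int_0^b|f|\,d\mu\le j(b)$. Lemma 1(i) then gives $F\in L^1(\mu)$. ∎

The Pohozaev identity holds for the model as an inequality, with deficit $\int h$.

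**Lemma 6.** *Put $\delta=\int_0^mh\,dt\ge0$. Then*
$$\int_0^tN\,d\mu\le a\,t\,j(t)\quad(0<t<m),\qquad \int_0^mN\,d\mu=-\delta.\tag{4.3}$$

*Proof.* Integration by parts gives
$$\int_0^t\tau f(\tau)\,d\mu(\tau)=-tj(t)+\int_0^tj\,d\tau.$$
Since $E(0^+)=0$, Tonelli's theorem gives
$$\int_0^tE\,d\mu=\int_0^tE'V\,d\tau-E(t)V(t).$$
Using $F=E-w/p'$ and $n/p'+a=n-1$, we obtain
$$\int_0^tN\,d\mu=a\,t\,j(t)-nE(t)V(t)-\int_0^th\,d\tau.$$
Both assertions follow, the second by letting $t\to m$. ∎

## 5. The Pohozaev identity forces equality

Define
$$\zeta(t)=-\frac1{j(t)}\int_0^tN\,d\mu,\qquad 0<t<m.$$
This function is $C^1$ and satisfies
$$w\zeta'=f\zeta-N.\tag{5.1}$$

**Lemma 7.** *We have $\zeta(0^+)=0$ and $\zeta'>0$ on $(0,m)$.*

*Proof.* We show that $f\zeta-N>0$ at each $t$, distinguishing three ranges.

*Range 1: $t<b$.* This occurs only in case A. Here $j'>0$ on $(0,t)$, and $j(t)\zeta(t)=\int_0^t\Phi j'\,d\tau$. Lemma 1(i) gives
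$$0<\zeta(t)<\Phi(t).\tag{5.2}$$
Since $f(t)<0$, we get $f\zeta-N=f(\zeta-\Phi)>0$.

*Range 2: $t\ge b$ and $F(t)<0$.* Here $f(t)\ge0$, and $\zeta(t)+at\ge0$ by (4.3). Hence
$$f\zeta-N=f\,(\zeta+at)-nF>0.$$

*Range 3: $F(t)\ge0$.* Here $f>0$ on $[t,m]$, and Lemma 1(ii) applies. If $N<0$ on $(0,t]$, then $\zeta(t)>0$ and the claim follows. Otherwise, $\Phi$ is strictly increasing on $[t,m]$. By (4.3) and $j(m^-)=0$,
$$j(t)\zeta(t)=\delta+\int_t^m\Phi f\,d\mu>\Phi(t)\int_t^mf\,d\mu=\Phi(t)j(t).$$
Again $f(\zeta-\Phi)>0$.

Finally, $\zeta(0^+)=0$ follows from (5.2) and Lemma 1(i) in case A, and from $j(0^+)>0$ in case B. ∎

**Proposition 8.** *On $G=\{u<m\}$ we have $g=w(u)$. Equivalently, $P=E(u)$ on $G$.*

*Proof.* Fix $\tau\in(b,m)$. Apply (2.3) with $\phi(t)=\big(\zeta(\min\{t,\tau\})-\zeta(\varepsilon)\big)_+$ and let $\varepsilon\to0$. By Lemmas 2 and 7, we may use monotone convergence on the left and dominated convergence on the right. We obtain
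$$\int_{\{u<\tau\}}\zeta'(u)g=\int_{\{u<\tau\}}f(u)\zeta(u)+\zeta(\tau)\int_{\{u\ge\tau\}}f(u).$$
On the other hand, (5.1) and the Pohozaev identity $\int_\Omega N(u)=0$ give
$$\int_{\{u<\tau\}}\zeta'(u)w(u)=\int_{\{u<\tau\}}f(u)\zeta(u)+\int_{\{u\ge\tau\}}N(u).$$
Since $\zeta'(\tau)>0$ and $f(\tau)>0$, (5.1) implies $\zeta(\tau)>\Phi(\tau)$. Subtracting the two identities therefore yields
$$\int_{\{u<\tau\}}\zeta'(u)\big(w(u)-g\big)\le\int_{\{u\ge\tau\}}f(u)\big(\Phi(u)-\Phi(\tau)\big).$$
As $\tau\to m$, the right side tends to $0$, because $\Phi$ is continuous at $m$. The integrand on the left is continuous, and it is nonnegative by (3.3) and Lemma 7. It must vanish on $G$. Since $\zeta'>0$, the proposition follows. ∎

## 6. Proof of Theorems A and B

**Step 1: equality holds in (4.1).** Let $\nu$ be the image under $u$ of Lebesgue measure on $G$. It is a nonzero, locally finite measure on $(0,m)$. For $\psi\in C_c^1((0,m))$, apply (2.3) with $\phi=\psi/j$. By Proposition 8,
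$$0=\int(w\phi'-f\phi)\,d\nu=\int\psi'\,\frac wj\,d\nu.$$
Thus $(w/j)\nu$ is a constant multiple of Lebesgue measure. That is, $\nu=\kappa\mu$ for some $\kappa>0$.

Next, apply (2.3) with $\phi(t)=(t-\tau)_+$, where $b<\tau<m$. As $\tau\to m$,
$$(m-\tau)f(m)\,|\{u=m\}|\le\int_{\{u>\tau\}}g=\kappa\int_\tau^mj\,dt=o(m-\tau).$$
So $\{u=m\}$ has measure zero. By (2.4) and (4.3),
$$0=\int_\Omega N(u)=\kappa\int_0^mN\,d\mu=-\kappa\delta.$$
Hence $h=0$ almost everywhere.

Put $\ell=nV/j$, a positive $C^1$ function on $(0,m)$. The equality $h=0$ and the definitions of $V$ and $j$ give
$$E'=\frac{n-1}\ell,\qquad w\ell'=f\ell-n.\tag{6.1}$$
Consequently $E\in C^2$, and
$$wE''=\frac n{n-1}(E')^2-fE',\qquad w\ell'+\ell(E'-f)=-1.\tag{6.2}$$

**Step 2: each component of $G$ has a centre.** On $G$ we have $g=w(u)>0$ and $P=E(u)$. By (3.1) and (6.2),
$$LP=wE''-fE'=\frac n{n-1}(E')^2-2fE'.$$
So equality holds in Lemma 3 at every point of $G$, with $\xi=E'(u)$. This gives
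$$SX=(E'-f)X,\qquad Sv=-v/\ell\quad\text{for }v\perp\nabla u.$$

Consider the $C^1$ map $Z(x)=x+\ell(u(x))X(x)$. Its derivative is
$$(DZ)v=v+\ell\,Sv+\ell'\,(\nabla u\cdot v)X.$$
This vanishes for $v\perp\nabla u$. For $v=X$ it equals $\big(1+\ell(E'-f)+\ell'w\big)X$, which vanishes by (6.2). Since $X\cdot\nabla u>0$, we get $DZ=0$.

On each component $G_0$ of $G$, the map $Z$ therefore equals a constant $z$. Applying $H^\circ$ to $z-x=\ell(u)X$ gives
$$H^\circ(z-x)=\rho(u(x))\quad\text{on }G_0,\qquad\text{where }\rho=\ell\,w^{1/p'}.\tag{6.3}$$

**Step 3: conclusion.** Since $w'=p'(E'-f)$, (6.2) gives $\rho'=-w^{-1/p}<0$. As $t\to m$, we have $w\to0$ and
$$\ell(t)=\frac{nV(t)}{\int_t^mf\,d\mu}\to\frac n{f(m)}.$$
Thus $\rho$ is a decreasing homeomorphism from $(0,m)$ onto $(0,R)$, for some $R\in(0,\infty]$. Let $U$ be its inverse, extended by $U(0)=m$.

By (6.3), $G_0\subset B_R(z)\setminus\{z\}$, and (1.2) holds on $G_0$. Suppose that points $x_k\in G_0$ converge to $x\in B_R(z)\setminus\{z\}$. Then $u(x_k)$ converges to a number in $(0,m)$. Superlevel sets are compact, so $x\in G$, and hence $x\in G_0$. Thus $G_0$ is open and closed in $B_R(z)\setminus\{z\}$. This set is connected because $n\ge2$, so it equals $G_0$.

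In the same way, $z\in\Omega$ and $u(z)=m$. If $R<\infty$, then $u\to0$ at $\partial B_R(z)$, so this boundary does not meet $\Omega$. Hence $B_R(z)$ is a component of $\Omega$. Every component of $\Omega$ meets $G$, so every component has this form, with the same $R$ and $U$.

Applying this conclusion to two solutions at once, as explained at the end of Section 2, shows that $R$ and $U$ depend neither on the solution nor on $H$. ∎

## 7. Proof of the corollaries

**Corollary C.** In both examples $b=1$ and $T=\infty$, and (A1) is clear.

For $f=t^q-t^s$ we have $F_0/f=t\sigma(t)$, where
$$\sigma(t)=\frac1{q+1}+\Big(\frac1{s+1}-\frac1{q+1}\Big)\frac1{1-t^{q-s}}.$$
On $(0,1)$, $\sigma$ is increasing and exceeds $\frac1{q+1}$. Hence $(F_0/f)'>\frac1{q+1}>\frac1p-\frac1n$, which is (A2). On $(1,\infty)$, the function
$$\frac{tf'}f=q+\frac{q-s}{t^{q-s}-1}$$
is decreasing, which is (A3).

For $f=t^{p-1}\log t$, both conditions follow from
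$$\Big(\frac{F_0}f\Big)'=\frac1p+\frac{1-\log t}{p^2\log^2t},\qquad \frac{tf'}f=p-1+\frac1{\log t}.$$

The Euclidean profile $Q$ exists by [St]. By (2.1), the functions listed in the corollary are solutions. By Theorem A, there are no others. ∎

**Corollary D.** For $f=\lambda t^q$ we have $(F_0/f)'=\frac1{q+1}$, so Theorem B applies when $q\le p^*-1$.

If $p<n$ and $q>p^*-1$, then
$$N(t)=\lambda\Big(\frac n{q+1}-a\Big)t^{q+1}-\frac{nc^p}{p'}<0.$$
This contradicts Lemma 2, whose proof in case B does not use the hypothesis on $(F_0/f)'$. So no solution exists in this range.

For the remaining examples, use $(F_0/f)'=1-F_0f'/f^2$.

* If $f$ is nonincreasing, then $(F_0/f)'\ge1$.
* If $f$ is concave, then $F_0(t)f'(t)\le\int_0^tff'\le f(t)^2/2$, so $(F_0/f)'\ge\frac12$.
* If $f=\lambda e^t$, then $(F_0/f)'=e^{-t}>0$.

In each case Theorem B applies in the stated range of $p$. ∎
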